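\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\myparagraph}[1]{\vspace{4pt}\noindent{\bf #1~~}}
\newcommand{\calQ}{{\cal Q}}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{{\bf 1}}
\newcommand{\be}{{\bf e}}
\newcommand{\Move}{\mbox{\tt Move}}
\newcommand{\Add}{\mbox{\tt Add}}
\newcommand{\Augment}{\mbox{\tt Augment}}

\begin{document}

\title{\Large\bf Minimizing a sum of submodular functions at the cost of its terms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a sum of integer-valued submodular terms $f_Q$ on a ground set of size $n$.
Term $f_Q$ depends on the variables in $Q$, is bounded by $U$, and can be evaluated in time $EO_Q$.
We give a randomized algorithm that minimizes $f$ exactly in time
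$\big(n+\sum_Q(|Q|^2EO_Q+|Q|^3)\big)^{1+o(1)}\log^{O(1)}U$.
Up to subpolynomial factors and powers of $\log U$, this is the time that the cutting plane
method of Lee, Sidford and Wong needs to minimize the terms one by one, ignoring their overlaps.
For terms of size $k$ it improves the bound of Axiotis et al.\ by a factor $k^4$.

The algorithm sends flow around cycles of a changing sparse graph. Each term controls
its own edges by a small cutting plane method. A Gaussian comparison inequality for the
Lov\'asz extension shows that these edges describe the term well enough.
\end{abstract}

\section{Introduction}
Our subject is the exact minimization of a set function
\begin{equation}
f(S)=\sum_{Q\in\calQ}f_Q(S\cap Q),\qquad S\subseteq V. \label{eq:f}
\end{equation}
The ground set $V$ has $n$ elements, $\calQ$ is a family of nonempty subsets of $V$, and each
$f_Q:2^Q\to\mathbb Z$ is submodular, with $f_Q(\varnothing)=0$ and $|f_Q|\le U$ for some $U\ge2$.

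Kolmogorov~\cite{Kol} solved this problem in time
\begin{equation}
O\Big(\big(n+\sum\nolimits_Q\alpha_Q\big)\big(n+\sum\nolimits_Q\beta_Q\big)\log U\Big). \label{eq:Kol}
\end{equation}
For a general term, $\alpha_Q=|Q|^2$ and $\beta_Q=|Q|^2+|Q|h_Q$, where $h_Q$ is the time to compute an exchange capacity
(essentially, to minimize the term plus a modular function).
This bound accounts for each term separately, but it is quadratic in the number of terms.
For polynomially bounded $U$, Axiotis et al.~\cite{AKMSV} reduced the problem to maximum flow. With the flow algorithm of~\cite{CKLPPS}
their running time is
\begin{equation}
k^2\big(n+\sum\nolimits_Q|Q|^2h_Q\big)^{1+o(1)},\qquad k=\max\nolimits_Q|Q|. \label{eq:AKMSV}
\end{equation}
This is almost linear in the number of terms. However, each term is minimized about $k^2|Q|^2$ times,
and one large term raises the cost of all the others.

A single term can be minimized in time $\tilde O(|Q|^2EO_Q+|Q|^3)$, where $EO_Q$ is the time of one
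evaluation~\cite{LSW,JLSW,EN26}. We show that the sum of these bounds is essentially enough for $f$.
Let $\gamma_Q$ be a known bound on the time to evaluate $f_Q$ on all prefixes of a given ordering of $Q$.
One can always take $\gamma_Q=O(|Q|\,EO_Q)$. Arithmetic on real numbers has unit cost.

\begin{theorem}\label{th:main}
Let $T=n+\sum_{Q\in\calQ}(|Q|\gamma_Q+|Q|^3)$. A minimizer of $f$ can be found,
with probability at least $1-1/T$, in time $T^{1+o(1)}\log^{O(1)}U$.
\end{theorem}

The four types of terms distinguished in~\cite{Kol} contribute to $T$ as follows, up to constant factors.
In (b) and (c), one evaluation of $g$ takes constant time.
\begin{center}
\begin{tabular}{llll}
 & term & $(\alpha_Q,\beta_Q)$ in~\eqref{eq:Kol} & contribution to $T$\\ \hline
(a) & $|Q|=2$ & $(1,1)$ & $1$\\
(b) & $g(|S|)$ & $(|Q|,|Q|)$ & $|Q|^2$\\
(c) & $g(|S\cap Q'|,|S\cap Q''|)$ & $(|Q|^2,|Q|)$ & $|Q|^3$\\
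(d) & general & $(|Q|^2,|Q|^2+|Q|h_Q)$ & $|Q|^2EO_Q+|Q|^3$
\end{tabular}
\end{center}
For (b) we first apply the known reduction to $O(|Q|^2)$ pairwise terms~\cite{KLT}.
Under the natural assumption $EO_Q+|Q|=O(h_Q)$ we have $T=O(n+\sum_Q\alpha_Q\beta_Q)$.
So the product of sums in~\eqref{eq:Kol} becomes a sum of products, and a further factor $|Q|$ is saved in case (d).
We also have $T=O(n+\sum_Q|Q|^2h_Q)$, which removes the factor $k^2$ from~\eqref{eq:AKMSV}.

\myparagraph{Applications}
Suppose that all terms have size $k$, cover $V$, and are given by value oracles.
Ignoring lower order factors, \eqref{eq:AKMSV} is $|\calQ|(k^6EO+k^7)$, and our bound is $|\calQ|(k^2EO+k^3)$.
Energies in computer vision often combine many pairwise terms with a few large ones.
With $O(n)$ pairwise terms and one term of size $n^{1/3}$ that can be evaluated in linear time,
\eqref{eq:AKMSV} is at least $n^{5/3}$, whereas $T=O(n)$.

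\myparagraph{Related work}
The closest result besides~\cite{Kol,AKMSV} is due to Dong et al.~\cite{DJLPY}.
They minimize $f$ with $\tilde O(|\calQ|k^2)$ evaluations, but their running time has an additional polynomial factor.
First-order methods for~\eqref{eq:f} are studied in~\cite{SK,NJJ,ENV}, and approximate minimization
of sums of terms of type (b) in~\cite{VBK}.

Several ideas used below come from earlier work. The flow formulation is that of~\cite{Kol},
and repeated approximate solution of the residual problem is used in~\cite{AKMSV}.
Augmenting along cycles of small cost-to-length ratio is the method of Chen et al.~\cite{CKLPPS};
we find the cycles with the data structure of~\cite{CKLMP} (see also~\cite{KMPS}).
As in~\cite{DJLPY}, each term is approximated from inside and from outside, and a query improves one of the two approximations.
The rule for dropping vectors in section~\ref{sec:rep}, and the determinant argument that counts them,
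are adapted from Atkinson and Vaidya~\cite{AV}. Lazy rank-one updates go back to Karmarkar~\cite{Kar},
and a recent cutting plane method based on them is~\cite{rankone}.
The Gaussian comparison is of Slepian--Sudakov--Fernique type, and we prove it by the usual interpolation~\cite{Kah,Cha}.
Our contribution is the way a term is presented to the cycle data structure, and the analysis that charges each term only its own cost.

\section{Problem formulation}
We write $x(S)=\sum_{i\in S}x_i$, $u^+=\max(u,0)$ and $u^-=\max(-u,0)$.
Unit vectors are denoted by $\be_i$, the all-ones vector of $\RR^Q$ by $\one$, and the Euclidean norm by $\|\cdot\|$.
Vectors indexed by different sets are padded with zeros before they are added. Put
\[
w_Q=\gamma_Q+|Q|^2,\qquad L=\lceil C_0\log_2(TU)\rceil,\qquad m=8TL,\qquad R=m^4,
\]
where $C_0$ is a sufficiently large constant. In estimates written in terms of $L$ and $m$, hidden constants do not depend on $C_0$.
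We may therefore assume that $L$ exceeds any absolute constant, and that any fixed power of $mU$ is at most $2^{L/2}$.

\myparagraph{Base polyhedra}
For a submodular $g:2^Q\to\RR$ with $g(\varnothing)=0$ let
\[
B(g)=\{x\in\RR^Q\mid x(Q)=g(Q),\ x(S)\le g(S)\ \ \forall S\subseteq Q\}.
\]
We use the following standard facts~\cite{Fuj}.
The greedy algorithm maximizes $v\cdot x$ over $B(g)$ by evaluating $g$ on the prefixes of one ordering.
The maximum $\hat g(v)$ is the Lov\'asz extension of $g$. It satisfies
$\hat g(u\vee v)+\hat g(u\wedge v)\le\hat g(u)+\hat g(v)$, as one sees by integrating over level sets.
The base polyhedron of a sum of submodular functions is the Minkowski sum of their base polyhedra.

\myparagraph{Networks and flows}
A {\em network} is a family of non-negative submodular functions $g_Q$ with $g_Q(\varnothing)=g_Q(Q)=0$,
where $Q\subseteq V\cup\{s,t\}$ and $|Q|\ge2$. In particular, $0\in B(g_Q)$.
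A {\em cut} is a set $X$ with $s\in X$, $t\notin X$, and its value is $\sum_Qg_Q(X\cap Q)$.
A {\em flow of value $\theta$} is a family of vectors $\varphi_Q\in B(g_Q)$ with
$\sum_Q\varphi_Q=\theta(\be_s-\be_t)$.
An arc $(i,j)$ of capacity $c$ is the term on $\{i,j\}$ that equals $c$ on $\{i\}$ and zero elsewhere.
Its base polyhedron is the segment from $0$ to $c(\be_i-\be_j)$. For arcs we put $w_Q=4$.

\begin{proposition}\label{prop:dual}
If all cuts have value at least $\theta\ge0$, then there is a flow of value $\theta$ with $\|\varphi_Q\|_\infty\le\theta$ for all $Q$.
\end{proposition}
\begin{proof}
Let $g'_Q(X)=\min_{Y\subseteq Q}\,(g_Q(Y)+\theta|X\triangle Y|)$. This is a partial minimum of a submodular function
of $(X,Y)$, so it is submodular, and $0\le g'_Q\le g_Q$. For every $X$, either $g'_Q(X)=g_Q(X)$ or $g'_Q(X)\ge\theta$.
Hence all cuts still have value at least $\theta$, which means that
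$\theta(\be_s-\be_t)\in B(\sum_Qg'_Q)=\sum_QB(g'_Q)$.
Finally, $B(g'_Q)\subseteq B(g_Q)\cap[-\theta,\theta]^Q$, since $g'_Q(\{i\})$ and $g'_Q(Q-\{i\})$ are at most $\theta$.
\end{proof}

Most of the paper is devoted to the following procedure, which we call a {\em phase}.

\begin{proposition}\label{prop:phase}
There are a number $\Lambda=m^{o(1)}L$ and a randomized procedure with the following properties.
The input is a network with $g_Q\le2^{L/2}$ and $L\sum_Q|Q|w_Q\le m$, where $w_Q\ge|Q|^2$ and the greedy algorithm for $g_Q$ takes time $O(w_Q)$.
The procedure fails with probability at most $2^{-L}$, and the expected time until it stops or fails is $m^{1+o(1)}L^{O(1)}$.
Unless it fails, it does one of two things:
\begin{itemize}
\item[(A)] it declares, correctly, that some cut has value less than $\Lambda R$;
\item[(B)] it returns $\theta\ge R/2$ and $\varphi_Q\in B(g_Q)$ with $\|\sum_Q\varphi_Q-\theta(\be_s-\be_t)\|_1\le m^2$.
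\end{itemize}
\end{proposition}

In section~\ref{sec:red} we derive Theorem~\ref{th:main} from this proposition.
Section~\ref{sec:rep} introduces the structure that the terms maintain.
The phase is described and analyzed in section~\ref{sec:alg}, and its running time is bounded in section~\ref{sec:impl}.
Three proofs are deferred to the appendices.

\section{Reduction to approximate flows}\label{sec:red}
We keep vectors $x_Q\in B(f_Q)$, initially obtained by the greedy algorithm.
Let $z=\sum_Qx_Q$ and $\bar f_Q(S)=f_Q(S)-x_Q(S)$, so that $0\le\bar f_Q\le3U$.
For $\eta\in\{0,1/n\}$ put $f^\eta(S)=f(S)+\eta|S|$. Then
\begin{equation}
f^\eta(S)+\sum_{i\in V}(z_i+\eta)^-=\sum_Q\bar f_Q(S\cap Q)+\sum_{i\in S}(z_i+\eta)^++\sum_{i\notin S}(z_i+\eta)^- .\label{eq:res}
\end{equation}
The right side is the value of the cut $S\cup\{s\}$ in the {\em residual network}.
This network consists of the terms $\bar f_Q$ with $|Q|\ge2$, arcs $(s,i)$ of capacity $(z_i+\eta)^-$, and arcs $(i,t)$ of capacity $(z_i+\eta)^+$.
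We omit arcs of zero capacity, so at most $n$ arcs remain and $L\sum_Q|Q|w_Q\le m$. The minimum cut has value
\[
G_\eta=\min_Sf^\eta(S)+\sum_{i\in V}(z_i+\eta)^-\ \ge\ 0 .
\]

\myparagraph{Scaling}
Fix $\eta$ and let $\delta=1/(10n)$. We maintain a bound $\Delta\ge G_\eta$, starting with $\Delta=2TU$ and stopping when $\Delta\le\delta$.
Multiply the residual network by $2\Lambda R/\Delta$, which leaves all values below $2^{L/2}$, and run a phase.
In case (A) we have $G_\eta<\Delta/2$, and we halve $\Delta$.

In case (B) we scale the output back and add $\varphi_Q$ to $x_Q$ for each original term. This keeps $x_Q\in B(f_Q)$.
After scaling back, $\theta\ge\Delta/(4\Lambda)$ and the error has $\ell_1$-norm at most $2\theta/m^2$.
Apart from this error, $z_i$ grows by the flow on $(s,i)$ and decreases by the flow on $(i,t)$.
Thus each $z_i+\eta$ moves towards zero without crossing it, and the negative ones gain $\theta$ in total.
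So $G_\eta$ drops by at least $\theta-2\theta/m^2\ge\theta/2$.
There are therefore $O(\Lambda)$ phases for each $\Delta$, and $O(\Lambda L)$ in all.

\myparagraph{Finding a minimizer}
We run this loop first with $\eta=1/n$, and then continue from the resulting vectors with $\eta=0$.
After the first run $G_{1/n}\le\delta$, and hence $G_0\le\delta+1\le2$.
The values $\theta$ in the second run thus sum to at most $4$, and the errors to at most $8/m^2\le\delta$.
Moving $z_i$ towards zero does not increase $(z_i+1/n)^-$. So at the end $G_0\le\delta$ and $G_{1/n}\le2\delta$.

Let $S^*$ be the inclusion-wise smallest minimizer of $f$. Since $f$ is integer-valued, $S^*$ also minimizes $f^{1/n}$.
Equation~\eqref{eq:res} with $S=S^*$ gives $z_i\le-1/n+2\delta$ for $i\in S^*$ and $z_i\ge-\delta$ for $i\notin S^*$.
Therefore $S^*=\{i\mid z_i<-1/(2n)\}$.

We abort the computation if it exceeds four times the bound on its expected time. It then finds $S^*$ with probability at least $1/2$.
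Taking the best set from $O(\log T)$ independent runs proves Theorem~\ref{th:main}.

\section{Representing a moving vector}\label{sec:rep}
We need to keep a changing vector $b\in\RR^k$ close to a positive combination of few vectors supplied by an oracle.
A {\em representation} consists of the {\em target} $b$ and nonzero {\em columns} $a_1,\ldots,a_J$.
Column $a_r$ has a weight $\lambda_r>0$, a reference weight $\mu_r>0$ and an integer {\em age}. We call $\lambda_r/\mu_r$ its {\em ratio}. Define
\[
\Phi=\frac12\Big\|b-\sum_r\lambda_ra_r\Big\|^2+\frac12\sum_r\Big(\frac{\lambda_r}{\mu_r}-1\Big)^2,\qquad
M=I+\sum_r\mu_r^2a_ra_r^{\top},
\]
and the norms $\|v\|_M=(v^\top Mv)^{1/2}$ and $\|d\|_*=(d^\top M^{-1}d)^{1/2}$.
Note that $\|v\|\le\|v\|_M$ and $\|\mu_ra_r\|_*\le1$.
The vector $y=M^{-1}(b-\sum_r\mu_ra_r)$ is the {\em price}.
Setting derivatives to zero shows that the minimizer of $\Phi$ over $\lambda\in\RR^J$ satisfies
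\begin{equation}
\lambda_r/\mu_r=1+\mu_ra_r\cdot y,\qquad b=y+\sum_r\lambda_ra_r,\qquad\Phi=\tfrac12\|y\|_M^2. \label{eq:opt}
\end{equation}
Suppose that we add $d$ to $b$ and minimize again. The price changes by $M^{-1}d$, each ratio changes by at most $\|d\|_*$,
and $\Phi$ changes by
\begin{equation}
y\cdot d+\tfrac12\|d\|_*^2. \label{eq:work}
\end{equation}

A representation is {\em settled} if $\lambda$ is the minimizer, all ratios lie in $(\frac12,2)$, and all ages are below $64$.
We start either with $b=0$ and no columns, or with one column $a_1=b$ of norm at least $1$, with age $0$ and $\lambda_1=\mu_1=1$.
In both cases $\Phi=0$. A settled representation supports two operations.
\begin{itemize}
\item $\Move(d)$ adds $d$ to $b$ and sets $\lambda$ to the new minimizer. It is allowed if the new ratios lie in $[\frac14,4]$,
for instance if $\|d\|_*\le\frac14$. We call~\eqref{eq:work} its {\em work}; this may be negative.
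\item $\Add(a)$ is allowed if $a\ne0$ and $a\cdot y\ge-\|a\|_*$. It puts $\mu=1/(4\|a\|_*)$ and sets the old weights to the minimizer for
the target $b-\mu a$. It then appends $a$ with weight $\mu$, reference weight $\mu$ and age $0$. The target remains $b$.
\end{itemize}
Both operations finish by settling the representation:
\begin{itemize}
\item[R1] {\em Reset} each column whose ratio is outside $(\frac12,2)$: put $\mu_r:=\lambda_r$ and increase its age by one.
\item[R2] Move $\lambda$ along the segment to the minimizer of $\Phi$. If a ratio reaches $\frac12$ or $2$, stop there and go to R1.
\item[R3] If all ages are below $64$, finish. Otherwise take a column $a_r$ of age at least $64$ and let $M_r=M-\mu_r^2a_ra_r^\top$.
If $\lambda_r^2a_r^\top M_r^{-1}a_r\ge\frac1{16}$, {\em renew} the column by setting its age to $0$, and repeat R3.
Otherwise {\em delete} it, set the remaining weights to the new minimizer, and go to R1.
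\end{itemize}
Additions, resets, renewals and deletions are called {\em events}. An event changes $M$ by rank at most one.
If we store $M^{-1}$, an operation takes time $O(k(k+J))$, plus the same amount per event.
The next proposition, proved in Appendix A, says that work pays for events.

\begin{proposition}\label{prop:rep}
Let $k\le2^L$. Suppose that a fixed vector $u$ with $\|u\|\le2^{4L}$ satisfies $u\cdot a\ge\|a\|$ for all columns
and $u\cdot b\le2^{4L}$ for all targets. Then every allowed operation terminates, and after it
\[
\Phi/2+E/32\le W+O(kL),\qquad J=O(kL+k\log(1+\Phi)),
\]
where $E$ is the number of events and $W$ is the total work so far.
\end{proposition}

\section{Augmenting cycle algorithm}\label{sec:alg}
We now describe a phase. Each term places a few edges in an ordinary graph, with costs derived from the price of a representation.
One more edge rewards flow from $s$ to $t$. We send flow around cycles of negative cost, so the total
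amount paid to the terms is at most the reward. By Proposition~\ref{prop:rep} this limits the number of events.
Costs of term $Q$ are multiplied by $w_Q$, which is roughly the time of one of its events.

\subsection{The graph}
Each edge $e$ has an orientation, a cost $c_e$, a length $l_e>0$ and a flow $\psi_e\in\RR$. There are no capacities.
For a circulation $\chi$ let $l(\chi)=\sum_el_e|\chi_e|$.

\begin{theorem}[{Chen et al.~\cite[Section 3]{CKLMP}}]\label{th:cycle}
Consider a multigraph with $O(m)$ nodes and edges at all times, in which $|c_e|$, $l_e$ and $1/l_e$ are at most $m^{O(1)}$.
There is $\kappa=m^{-o(1)}\le1$ such that, for any $\epsilon\in[m^{-O(1)},1]$, a deterministic data structure
performs any sequence of $p$ of the following operations in time $O((m+p)/\kappa)$.
\begin{itemize}
\item Insert an edge with zero flow, read the flow on an edge, or delete an edge.
\item \Augment: either certify that $c\cdot\chi+l(\chi)\ge0$ for all circulations $\chi$,
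or add to $\psi$ a circulation $\chi$ with $c\cdot\chi=-\kappa\epsilon$ and $l(\chi)\le\epsilon$.
\end{itemize}
After an augmentation some edges are {\em reported}. Since the insertion or previous report of $e$, the value $l_e\psi_e$ has changed
by at least $\epsilon$ if $e$ is reported, and by less than $2\epsilon$ if it is not.
\end{theorem}

This is their fully dynamic minimum ratio cycle structure, with the usual bookkeeping of flows.
The structure maintains a slowly changing forest that contains $m^{o(1)}$ copies of each edge.
It describes an $m^{o(1)}$-approximate minimizer of $c\cdot\chi/l(\chi)$ by $m^{o(1)}$ forest paths and single edges.
Dynamic trees~\cite{CKLPPS} send flow along the paths and signal each copy that has accumulated $\epsilon/m^{o(1)}$ units of length.
When a copy is signalled or leaves the forest, or an edge is used directly, we read the flow on the edge
and report it if the change has reached $\epsilon$.

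We take $\epsilon=\kappa/L^{10}$. The node set is $V\cup\{s,t\}$.
A permanent {\em return edge} $(t,s)$ has cost $-m/R$ and length $m/(2R)$; its flow is denoted by $\theta$.
Every other edge belongs to a term. Let $\varphi_Q$ be the sum of $\psi_{ij}(\be_i-\be_j)$ over all edges $(i,j)$
that term $Q$ has inserted, where a deleted edge counts with its last flow. Since only circulations are added, we always have
\begin{equation}
\sum\nolimits_Q\varphi_Q=\theta(\be_s-\be_t). \label{eq:cons}
\end{equation}

\subsection{The edges of a term}\label{sec:epoch}
Fix a term $Q$, and write $k=|Q|$ and $w=w_Q$. Let
\[
P=B(g_Q)+R\one,\qquad H(v)=\max_{a\in P}a\cdot v=\hat g_Q(v)+R\,v(Q).
\]
Then $R\one\in P$, and all $a\in P$ satisfy $a(Q)=kR$ and $\|a\|\le2^L$.
To {\em test} a vector $v$ is to find a maximizer $a$ by the greedy algorithm.
The vector is {\em accepted} if $a\cdot v\le0$, and {\em rejected by $a$} otherwise.

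The term keeps a {\em main representation} with columns in $P$, starting from the single column $R\one$.
Its target is brought up to date only between {\em epochs}, at which times it equals $\varphi_Q+R\one$.
Proposition~\ref{prop:rep} applies with $u=2^L\one$.
During an epoch, $M$, $\|\cdot\|_*$ and the price $y^\circ$ refer to the state at its opening.

\myparagraph{Opening an epoch}
Choose vectors $\xi^1,\ldots,\xi^L\in\RR^Q$ such that
\begin{equation}
\|\xi^p\|_M\le1\quad\forall p,\qquad\quad
\rho_{ij}:=\max_p|\xi^p_i-\xi^p_j|\ \ge\ \frac{\|\be_i-\be_j\|_*}{15\sqrt k}\quad\forall i,j. \label{eq:xi}
\end{equation}
Section~\ref{sec:impl} shows how to do this. Test the $2L$ vectors $y^\circ\pm\xi^p$.
If one of them is rejected by $a$, then $a\cdot y^\circ\ge-\|a\|_*$. In this case call $\Add(a)$, end the epoch, and open a new one.
If all are accepted, define a metric on $Q$ by
\[
\ell_{ij}=\frac{\rho_{ij}}{16L^3}+\frac1{4R}\qquad(i\ne j).
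\]
Compute a {\em spanner}: a graph on $Q$ with at most $kL$ edges in which every pair $i,j$ is joined by a path of $\ell$-length at most $L\ell_{ij}$.
This takes time $O(k^2L)$~\cite{RTZ}.

\myparagraph{Steps}
Let $D$ be the change of $\varphi_Q$ since the opening. We would like the costs to respond to $D$,
but computing $M^{-1}D$ often enough would be too slow. We use a random estimate $\tilde D$ instead, initially zero.
At the start of a {\em step} the term sets
\[
y=y^\circ+4M^{-1}\tilde D
\]
and inserts each spanner edge $(i,j)$ with cost $w(y_i-y_j)$ and length $w\ell_{ij}$.
The step is complete once these edges have been reported at least $w/k$ times in total. The term then reads their flows and deletes them. Let
\[
d=\sum\psi_{ij}(\be_i-\be_j),\qquad \nu=\sum\ell_{ij}|\psi_{ij}|,
\]
where the sums are over the edges of the step. Pick one edge $(i,j)$ with probability $\ell_{ij}|\psi_{ij}|/\nu$, and add
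$\tilde d={\rm sign}(\psi_{ij})\,(\nu/\ell_{ij})(\be_i-\be_j)$ to $\tilde D$. (If $\nu=0$, let $\tilde d=0$.) Thus $\EE\,\tilde d=d$.

\myparagraph{Closing an epoch}
An epoch ends for one of three reasons:
\begin{itemize}
\item[(1)] it has completed $K=\lceil k/(\kappa\epsilon)\rceil$ steps;
\item[(2)] $\|\tilde D\|_*\ge1/20$;
\item[(3)] a tested vector is rejected, either at the opening or in step S3 below.
\end{itemize}
To close an epoch that passed its opening, delete its remaining edges and call $\Move(D)$. The next epoch is opened before any further augmentation.

Let $wC$ be the total cost of the flow sent so far through the edges of the epoch.
The following proposition, proved in Appendix B, says that $C$ nearly covers the work of closing, and exceeds it in case~(2).

\begin{proposition}\label{prop:epoch}
Given the history before an epoch, with probability $1-2^{-\Omega(L^2)}$ the following holds throughout the epoch:
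\[
\|\tilde D\|_*\le\tfrac1{16},\qquad\|D\|_*\le\tfrac18,\qquad
C\ \ge\ y^\circ\cdot D+\tfrac12\|D\|_*^2+\|\tilde D\|_*^2-10^{-4}.
\]
\end{proposition}

We say that the phase {\em fails} if one of these inequalities is violated in some epoch.
All statements below concern the time before a failure. In particular, $\Move(D)$ is always allowed.

\subsection{The main loop}\label{sec:clock}
When \Augment\ finds no circulation we would like to conclude that there is a small cut.
This would be correct if in every term the vector
\[
q=2y-y^\circ=y^\circ+8M^{-1}\tilde D
\]
were accepted. However, $q$ changes after each step, and we cannot afford to test it so often.
We will certify only an average of its values.

The average is taken with respect to a {\em clock} $\tau\in[0,1]$, which runs only while \Augment\ finds nothing.
Each term keeps a second representation, its {\em record}, in $\RR^{k+1}$. The record is initially empty.
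Its target is $\int_0^\tau\hat q\,d\tau'$, where $\hat q=2^{2L}(q,1)$. Let $\pi$ be its price.
As long as $q$ is fixed and no event occurs, $\pi$ and the ratios are affine functions of $\tau$.
The {\em alarm} of the term is the first time, not before the present, at which $\pi\cdot\hat q\ge0$ or a ratio of the record equals $\frac12$ or $2$.
The record is updated by \Move\ only at its alarm, or just before $q$ changes. Alarms are recomputed after each change.

The phase proceeds as follows.
\begin{itemize}
\item[S0] Put $\tau=0$, insert the return edge, and open an epoch for each term.
\item[S1] If $\theta\ge R$, close all epochs and stop with outcome (B). Otherwise call \Augment.
If it adds a circulation, process the reports as in section~\ref{sec:epoch} and repeat S1.
\item[S2] If no alarm is earlier than $1$, advance the clock to $1$ and stop with outcome (A).
Otherwise advance it to the earliest alarm and update the record of that term. If this causes an event, go to S1.
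\item[S3] Now $\pi\cdot\hat q\ge0$ for this term. Test $q$. If it is accepted, call $\Add(\hat q)$ in the record.
If it is rejected by $a$, close the epoch; if closing causes no event in the main representation, call $\Add(a)$ there; then open a new epoch.
Go to S1.
\end{itemize}
The call $\Add(a)$ in S3 is allowed. Indeed, $M$ has not changed, and the new price $y'=y^\circ+M^{-1}D$ satisfies
$\|q-y'\|_M\le8\|\tilde D\|_*+\|D\|_*\le1$. Hence $a\cdot y'\ge a\cdot q-\|a\|_*\ge-\|a\|_*$.
Note that every epoch that ends for reason (3) causes at least one event in the main representation.

\subsection{Counting augmentations and events}
Let $A$ be the number of augmentations and $N_Q$ the number of epochs of term $Q$.
Let $\Phi_Q$ and $E_Q$ be the potential and the number of events of its main representation.

\begin{proposition}\label{prop:count}
Throughout the phase, $\kappa\epsilon A+\sum_Qw_Q(E_Q+N_Q)=O(m)$.
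Each settled main representation has $\Phi_Q=O(m)$ and $\sum_r\lambda_r\le2$.
Each record has $O(|Q|L)$ events, and its potential is $O(|Q|L)$ when settled.
Both representations of $Q$ have $O(|Q|L)$ columns.
\end{proposition}
\begin{proof}
Take any moment between operations, and imagine that all open epochs are closed now.
Let $W_Q$ be the total work in the main representation, and $w_QC_Q$ the total cost of the flow sent through edges of $Q$.
An augmentation changes $\theta$ by at most $2\epsilon R/m\le R$, so $\theta\le2R$.
Each augmentation costs $-\kappa\epsilon$. Therefore
\begin{equation}
\kappa\epsilon A+\sum\nolimits_Qw_QC_Q=m\theta/R\le2m. \label{eq:pay}
\end{equation}
Let $N^i_Q$ count the epochs that ended for reason ($i$), so that $N_Q\le N^1_Q+N^2_Q+N^3_Q+1$ and $N^3_Q\le E_Q$.
By Propositions~\ref{prop:epoch} and~\ref{prop:rep},
\[
C_Q\ \ge\ W_Q+\frac{N^2_Q}{400}-\frac{N_Q}{10^4}\ \ge\ \frac{\Phi_Q}2+\frac{E_Q}{32}+\frac{N^2_Q}{400}-\frac{N_Q}{10^4}-O(|Q|L).
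\]
The augmentations have total length at most $\epsilon A$, so there are at most $A$ reports.
An epoch that ends for reason (1) has at least $Kw_Q/|Q|\ge w_Q/(\kappa\epsilon)$ reports. Hence $\kappa\epsilon A\ge\sum_Qw_QN^1_Q$.
Apply this to half of the first term in~\eqref{eq:pay}, and use $L\sum_Q|Q|w_Q\le m$. We obtain
\[
\kappa\epsilon A+\sum\nolimits_Qw_Q(\Phi_Q+E_Q+N_Q)=O(m).
\]
The imagined closing can only increase the counts. To bound $\Phi_Q$ in an actual settled state, take the moment at which that state was reached.
By~\eqref{eq:opt} its price satisfies $\|y^\circ\|=O(\sqrt m)$.
Summing coordinates in~\eqref{eq:opt} gives $kR=y^\circ(Q)+kR\sum_r\lambda_r$, so $\sum_r\lambda_r\le2$.

It follows that $\|y\|$ and $\|q\|$ are $O(\sqrt m)$. This is established before the edges of an epoch are inserted,
so by induction all costs are in the range required by Theorem~\ref{th:cycle}.
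It also shows that Proposition~\ref{prop:rep} applies to the record, with $u=2^L\be_{k+1}$.
The work of a \Move\ in the record is the integral of $\pi\cdot\hat q$ over the elapsed time,
which is non-positive by the choice of alarms. The remaining claims now follow from Proposition~\ref{prop:rep}.
\end{proof}

Only $O(m)$ epochs are opened before a failure, so the phase fails with probability $O(m)2^{-\Omega(L^2)}\le2^{-L}$.
Every pass through S2--S3 except the last causes an event. Hence the phase terminates.

\subsection{Correctness}
\myparagraph{Outcome (B)}
Using the main representations, we return $\theta/2$ and the vectors
$\varphi'_Q=\frac12\sum_r\lambda_r(a_r-R\one)$.
They lie in $B(g_Q)$, because $\sum_r\lambda_r\le2$ and $0\in B(g_Q)$.
The vector $\varphi_Q-2\varphi'_Q$ is orthogonal to $\one$, and by~\eqref{eq:opt} it differs from the price by a multiple of $\one$.
So its Euclidean norm is $O(\sqrt m)$. By~\eqref{eq:cons} the total error is $O(m^{3/2})\le m^2$ in the $\ell_1$-norm, as required.

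\myparagraph{Outcome (A)}
Here we need submodularity. It turns the $2L$ tests made at the opening into a statement
about all vectors that are Lipschitz with respect to $\rho$. The proof is in Appendix C.

\begin{proposition}\label{prop:gauss}
During an epoch that passed its opening, let $v\in\RR^Q$ satisfy $|v_i-v_j|\le\rho_{ij}/(4L^2)$ for all $i,j$.
Then for every $\varphi^*\in B(g_Q)$,
\[
(y+v/4)\cdot(\varphi^*-\varphi_Q)\ \le\ \tfrac12\,q\cdot(\varphi^*+R\one)+O(kL).
\]
\end{proposition}

\begin{proposition}\label{prop:cut}
Let $\Lambda=C_1L/\kappa$ for a large constant $C_1$. If the clock reaches $1$, then some cut has value less than $\Lambda R$.
\end{proposition}
\begin{proof}
Otherwise Proposition~\ref{prop:dual} gives a flow $\varphi^*$ of value $\Lambda R$ with $\|\varphi^*_Q\|_1\le|Q|\Lambda R$.
Put $a^*_Q=\varphi^*_Q+R\one$.

Consider a moment at which the clock is running, and a term $Q$. The coordinates of $d_Q=\varphi^*_Q-\varphi_Q$ sum to zero.
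Transport its positive part to its negative part optimally for the metric $\rho_{ij}/(4L^2)$.
This moves mass $\|d_Q\|_1/2$. By linear programming duality it costs $v_Q\cdot d_Q$, for some $v_Q$ as in Proposition~\ref{prop:gauss}.
Route the transport along short paths of the spanner. The resulting flow has cost $w_Q\,y_Q\cdot d_Q$ and length at most
$w_Q\,(v_Q\cdot d_Q/4+L\|d_Q\|_1/(8R))$.

By~\eqref{eq:cons}, these flows form a circulation $\chi$ together with $\Lambda R-\theta\ge(\Lambda-1)R$ units on the return edge.
Since \Augment\ has certified $c\cdot\chi+l(\chi)\ge0$, Proposition~\ref{prop:gauss} yields
\[
\frac{(\Lambda-1)m}2\ \le\ \frac12\sum_Qw_Q\,q_Q\cdot a^*_Q+O(m)+\frac L{8R}\sum_Qw_Q\big(\|\varphi^*_Q\|_1+\|\varphi_Q\|_1\big).
\]
The vectors $\varphi^*_Q$ contribute at most $\Lambda m/8$ to the last term.
All edges of $Q$ have length at least $w_Q/(4R)$, so $\sum_Qw_Q\|\varphi_Q\|_1\le8R\epsilon A=O(Rm/\kappa)$. Thus
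\begin{equation}
\frac{3\Lambda m}8\ \le\ \frac12\sum_Qw_Q\,q_Q\cdot a^*_Q+O(mL/\kappa). \label{eq:now}
\end{equation}

Now update all records to time $1$. The columns of a record have the form $2^{2L}(q_r,1)$, where $q_r$ was accepted, so $q_r\cdot a^*_Q\le0$.
Its weights are positive and its price has norm $O(\sqrt{|Q|L})$. By~\eqref{eq:opt},
\[
\int_0^1q_Q\cdot a^*_Q\,d\tau\ \le\ 2^{-2L}\,\|\pi\|\,\|a^*_Q\|\ \le\ 1 .
\]
Integrating~\eqref{eq:now} over $\tau$ gives $\Lambda=O(L/\kappa)$, which is false for large $C_1$.
\end{proof}

\section{Efficient implementation}\label{sec:impl}
It remains to bound the time of a phase. Recall that both representations of a term have $O(kL)$ columns.

\myparagraph{Openings}
To obtain~\eqref{eq:xi}, draw $\zeta=M^{-1}(\omega_0+\sum_r\omega_r\mu_ra_r)$,
where the coordinates of $\omega_0\in\RR^Q$ and the numbers $\omega_r$ are independent random signs.
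Let $\xi=\zeta/(10\sqrt k)$ if $\|\zeta\|_M\le10\sqrt k$, and $\xi=0$ otherwise.
The covariance of $\zeta$ is $M^{-1}$, so $\EE\|\zeta\|_M^2=k$ and the second case has probability at most $1/100$.
The variable $\zeta_i-\zeta_j$ has variance $\|\be_i-\be_j\|_*^2$, and its fourth moment is at most three times the squared variance.
By the Paley--Zygmund inequality, its square is at least half the variance with probability at least $1/12$.
So one sample serves a given pair $i,j$ with probability at least $1/14$, and $L$ samples serve all pairs with probability at least $1/2$.
We check~\eqref{eq:xi} and resample if necessary.
Including the tests, the spanner and the closing \Move, an epoch takes expected time $O(wL^2)$ apart from its steps and events.

\myparagraph{Steps and events}
A step changes $\tilde D$ by a multiple of $\be_i-\be_j$. Hence $M^{-1}\tilde D$, $\|\tilde D\|_*$, $y$ and $q$
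can be updated in time $O(k)$ from two columns of $M^{-1}$.
Let $M'$ be the matrix of the record, and let $F$ be the matrix formed by its columns.
Given $M'^{-1}\hat q$ and $F^\top M'^{-1}\hat q$, we can compute the alarm and carry out a \Move\ in the record in time $O(kL)$, not counting events.
To update these two vectors we store the products
\[
M'^{-1}\begin{pmatrix}M^{-1}\\0\end{pmatrix}\qquad\mbox{and}\qquad F^\top M'^{-1}\begin{pmatrix}M^{-1}\\0\end{pmatrix}.
\]
A step again needs only two columns of each.
An event in either representation changes $M^{-1}$ or $M'^{-1}$ by rank at most one, and adds or removes at most one column of $F$.
So the products can be updated in time $O(k^2L)$. Within the same time we recompute all vectors after an event or an opening.
The alarms are kept in a heap.

\myparagraph{Total time}
A step needs $O(kL)$ arithmetic operations and $O(kL)$ operations of Theorem~\ref{th:cycle}.
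A complete step has at least $w/k\ge k$ reports, and we charge it to them. An incomplete step is charged to its epoch.
An event, together with a pass through S1--S3, needs $O(wL)$ time and $O(1)$ operations of Theorem~\ref{th:cycle}.
There are at most $A=O(mL^{10}/\kappa^2)$ reports.
By Proposition~\ref{prop:count} the expected time of a phase is therefore $O(mL^{11}/\kappa^3)$.
This completes the proof of Proposition~\ref{prop:phase}, and hence of Theorem~\ref{th:main}.

\section{Conclusions and future work}
We have shown that a sum of submodular terms can be minimized in almost the time that
the algorithms of~\cite{LSW,JLSW} need for the terms separately.
A polynomial improvement of the contribution $|Q|^2EO_Q+|Q|^3$ would improve their bound for a single submodular function.

Our algorithm is randomized and weakly polynomial, and we have not analyzed its numerical precision.
For a single term the dependence on $U$ can be removed~\cite{EN26}.
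Doing so for sums would give a strongly polynomial almost-linear algorithm for minimum $s$-$t$ cut.
The method also makes no use of special structure beyond a fast greedy algorithm.
In particular, terms of types (b) and (c) are charged more than is needed to minimize them alone.

\section*{Appendix A: Proof of Proposition~\ref{prop:rep}}
\myparagraph{Changes of the potential}
An addition shifts the target of the old columns by $-\mu a$, which has $\|\cdot\|_*$-norm $\frac14$.
By~\eqref{eq:work} it raises $\Phi$ by at most $\frac14+\frac1{32}\le1$.

Before a deletion of $a_r$, the other weights are the minimizer for the target $b-\lambda_ra_r$, with matrix $M_r$ and the same price $y$.
The deletion shifts this target by $\lambda_ra_r$, whose norm with respect to $M_r^{-1}$ is below $\frac14$.
By~\eqref{eq:opt}, $y\cdot\lambda_ra_r=\frac{\lambda_r}{\mu_r}(\frac{\lambda_r}{\mu_r}-1)\le2$. So $\Phi$ rises by at most $3$.

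In both cases the other ratios change by at most $\frac14$. Hence all ratios always lie in $[\frac14,4]$,
and a reset changes $\mu_r$ by a factor of at most $4$.
A reset lowers $\Phi$ by at least $\frac18$. Step R2 and renewals do not raise $\Phi$.
During one operation there are finitely many deletions. Since $\Phi\ge0$, there are finitely many resets, and hence finitely many renewals.
So the operation terminates.

Let $E_{\rm add},E_{\rm del},E_{\rm ren},E_{\rm res}$ count the four kinds of events.
Then $E_{\rm add}\le E_{\rm del}+J$ and $64(E_{\rm del}+E_{\rm ren})\le E_{\rm res}$. It follows that $E\le J+2E_{\rm res}$ and
\[
\Phi\le W+E_{\rm add}+3E_{\rm del}-E_{\rm res}/8\le W+J-E_{\rm res}/16 .
\]
Consequently,
\begin{equation}
\Phi+E/32\le W+2J. \label{eq:events}
\end{equation}

\myparagraph{The number of columns}
In a settled state, number the columns in the order in which their ages were last set to $0$.
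Consider that moment for column $r$. Let $\mu'_r$ be its reference weight then, and let $M'_r$ be $I$ plus the contributions to $M$ of all other columns then.
We have $\mu_r'^2\,a_r^\top M_r'^{-1}a_r\ge\frac1{64}$. This is clear for an initial or added column, and for a renewed one it follows from $\mu'_r\ge\lambda_r/2$.

Columns $1,\ldots,r-1$ were present at that moment. Since then each of the columns $1,\ldots,r$ has been reset fewer than $64$ times,
so its reference weight has changed by a factor of at most $4^{64}$.
The current matrix $M_{<r}=I+\sum_{p<r}\mu_p^2a_pa_p^\top$ therefore satisfies $M_{<r}\preceq4^{128}M'_r$,
and $\mu_r^2a_r^\top M_{<r}^{-1}a_r\ge c$ for an absolute constant $c>0$. Hence
\[
\det M=\prod_r\big(1+\mu_r^2a_r^\top M_{<r}^{-1}a_r\big)\ge(1+c)^J .
\]
On the other hand, by~\eqref{eq:opt},
\[
\sum_r\mu_r\|a_r\|\le2\sum_r\lambda_r\,u\cdot a_r=2\,u\cdot(b-y)\le2^{4L+1}(1+\sqrt{2\Phi}).
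\]
All eigenvalues of $M$ are thus at most $2^{O(L)}(1+\Phi)$. Comparing the two bounds gives $J=O(kL+k\log(1+\Phi))$.
Since $k\le2^L$, this implies $2J\le\Phi/2+O(kL)$, and~\eqref{eq:events} gives the other claim. \qed

\section*{Appendix B: Proof of Proposition~\ref{prop:epoch}}
We first bound the size of a step, complete or not. Before its latest augmentation the step had fewer than $w/k$ reports.
Each of them accounts for a change of at most $3\epsilon$ in some $l_e\psi_e$.
Each of the at most $kL$ edges had an unreported change of at most $2\epsilon$, and the latest augmentation adds at most $\epsilon$ in total.
Since $w\ge k^2$,
\[
w\nu\le3\epsilon w/k+2\epsilon kL+\epsilon\le6L\epsilon w/k .
\]
By~\eqref{eq:xi}, $\|\be_i-\be_j\|_*\le240\sqrt k\,L^3\ell_{ij}$. Hence $\|d\|_*$ and $\|\tilde d\|_*$ are at most
$\sigma=1440L^4\epsilon/\sqrt k$. The choice of $\epsilon$ and $K$ gives
\[
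K\sigma^2=O(L^8\epsilon/\kappa)=O(L^{-2}).
\]
Let $\beta=10^{-5}$. As $L$ is large, both $\sigma$ and $K\sigma^2$ are at most $\beta$.
Rule (2) then guarantees $\|\tilde D\|_*\le\frac1{20}+\sigma\le\frac1{16}$.

Let $d_p$ and $\tilde d_p$ belong to step $p$, let $\tilde D_p=\tilde d_1+\ldots+\tilde d_p$, and write $\langle d,d'\rangle=d^\top M^{-1}d'$.
The vector $d_p$ is determined before $\tilde d_p$ is drawn. So the partial sums, over complete steps, of
\[
d_p-\tilde d_p\qquad\mbox{and}\qquad\langle\tilde D_{p-1},\,d_p-\tilde d_p\rangle
\]
are martingales. Each has at most $K$ increments of norm at most $2\sigma$, using $\|\cdot\|_*$ for the first.
A martingale in a Hilbert space that starts at zero and has $K$ increments of norm at most $c$ ever reaches norm $\beta$
with probability at most $2\exp(-\beta^2/(2Kc^2))$~\cite[Theorem 3.5]{Pin}.
Hence with probability $1-2^{-\Omega(L^2)}$ both martingales stay below $\beta$ in norm. Assume that they do.

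Allowing for one incomplete step, we have $\|D-\tilde D\|_*\le\beta+\sigma\le2\beta$. This gives $\|D\|_*\le\frac18$ and
$\frac12\|D\|_*^2\le\|\tilde D\|_*^2+4\beta^2$. By the definition of the edge costs,
\[
C=y^\circ\cdot D+4\sum\nolimits_p\langle\tilde D_{p-1},d_p\rangle .
\]
An incomplete step contributes at least $-\sigma$ to the second term. For the complete steps,
$2\sum_p\langle\tilde D_{p-1},\tilde d_p\rangle=\|\tilde D\|_*^2-\sum_p\|\tilde d_p\|_*^2$. Therefore
\[
C\ \ge\ y^\circ\cdot D+2\|\tilde D\|_*^2-2K\sigma^2-4\beta-\sigma
\ \ge\ y^\circ\cdot D+\tfrac12\|D\|_*^2+\|\tilde D\|_*^2-10^{-4},
\]
which is the last claim. \qed

\section*{Appendix C: Proof of Proposition~\ref{prop:gauss}}
\myparagraph{Gaussian comparison}
Let $X$ and $Y$ be independent centered Gaussian vectors in $\RR^Q$ such that
$\Gamma_{ij}:=\EE(Y_i-Y_j)^2-\EE(X_i-X_j)^2\ge0$ for all $i,j$. We claim that
\begin{equation}
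\EE\,H(y^\circ+X)\le\EE\,H(y^\circ+Y). \label{eq:slep}
\end{equation}
Let $\tilde H$ be the convolution of $H$ with a smooth probability density of compact support.
Since $H$ is submodular on $\RR^Q$, we have $\partial_{ij}\tilde H\le0$ for $i\ne j$.
Since $H(v+c\one)=H(v)+ckR$, each row of the Hessian of $\tilde H$ sums to zero.
Let $Z_u=y^\circ+\sqrt{1-u}\,X+\sqrt u\,Y$ for $u\in[0,1]$. Gaussian integration by parts gives
\[
\frac d{du}\EE\,\tilde H(Z_u)=\frac12\sum_{i,j}(\EE Y_iY_j-\EE X_iX_j)\,\EE\,\partial_{ij}\tilde H(Z_u)
=-\frac12\sum_{i<j}\Gamma_{ij}\,\EE\,\partial_{ij}\tilde H(Z_u)\ \ge\ 0 .
\]
As the support shrinks to the origin, $\tilde H$ converges uniformly to the Lipschitz function $H$. This proves~\eqref{eq:slep}.

\myparagraph{Lipschitz vectors are almost accepted}
Take independent standard Gaussians $\omega_0,\ldots,\omega_L$ and put
\[
X=2\omega_0v,\qquad Y=\frac1{2L^2}\sum_{p=1}^L\omega_p\xi^p .
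\]
Then $\EE(X_i-X_j)^2\le\rho_{ij}^2/(4L^4)\le\EE(Y_i-Y_j)^2$, so~\eqref{eq:slep} applies.

All vectors $y^\circ\pm\xi^p$ were accepted, so $H\le0$ on their convex hull. In particular $H(y^\circ)\le0$.
Since $\|\xi^p\|\le1$, the distance from $y^\circ+Y$ to this hull is at most $(\sum_{p\ge1}|\omega_p|/(2L^2)-1)^+$.
The function $H$ is $2^L$-Lipschitz, and Jensen's inequality gives
\[
\EE\,H(y^\circ+Y)\le2^L\,\EE\big(|\omega_1|/(2L)-1\big)^+\le2^Le^{-2L^2}\le1 .
\]
The function $c\mapsto H(y^\circ+cv)+H(y^\circ-cv)$ is even and convex, and $\EE|2\omega_0|\ge1$. Hence
\[
H(y^\circ+v)+H(y^\circ-v)\le2\,\EE\,H(y^\circ+X)\le2 .
\]
Adding a multiple of $\one$ to $v$ changes the two terms on the left by opposite amounts, and it does not affect the proposition.
We may therefore assume that both terms are at most $1$. Equivalently,
\begin{equation}
|v\cdot a|\le1-y^\circ\cdot a\qquad\forall a\in P. \label{eq:v}
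\end{equation}

\myparagraph{The estimate}
Put $\tilde y=y+v/4$, $a^*=\varphi^*+R\one$ and $b=\varphi_Q+R\one$. We have to bound $\tilde y\cdot(a^*-b)$.
Since $\tilde y=\frac12q+\frac14y^\circ+\frac14(y^\circ+v)$, inequality~\eqref{eq:v} and $H(y^\circ)\le0$ give
\[
\tilde y\cdot a^*\le\tfrac12\,q\cdot a^*+\tfrac14 .
\]
It remains to show that $\tilde y\cdot b\ge-O(kL)$.
The vector $b$ differs from the target at the opening by $D$, and $\|D\|_*\le\frac18$. By~\eqref{eq:opt},
\[
b=y'+\sum_r\lambda'_ra_r,\qquad\|y'-y^\circ\|\le\tfrac18,\qquad0<\lambda'_r\le4\mu_r .
\]

Consider first the columns. The representation was settled at the opening, so $|\mu_ra_r\cdot y^\circ|\le1$,
and $\mu_r\le2\lambda_r\le4$ by Proposition~\ref{prop:count}.
Then~\eqref{eq:v} gives $|\mu_ra_r\cdot v|\le5$. Also $|\mu_ra_r\cdot(y-y^\circ)|\le4\|\tilde D\|_*\le\frac14$.
Thus each of the $O(kL)$ columns contributes $O(1)$ in absolute value to $\tilde y\cdot b$.

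Now consider $y'$. Taking $a=R\one$ in~\eqref{eq:v} gives $|v(Q)|\le1+\sqrt k\,\|y^\circ\|$.
The coordinates of $v$ differ by at most $1$, so $\|v\|\le\|y^\circ\|+2\sqrt k$.
Hence $\|\tilde y-y^\circ\|\le\frac14\|y^\circ\|+\sqrt k$, and
\[
\tilde y\cdot y'\ \ge\ \|y^\circ\|^2-\|\tilde y-y^\circ\|\,\|y^\circ\|-\tfrac18\|\tilde y\|
\ \ge\ \tfrac34\|y^\circ\|^2-O(\sqrt k)(1+\|y^\circ\|)\ \ge\ -O(k).
\]
Together these give $\tilde y\cdot b\ge-O(kL)$. \qed

\end{document}
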